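\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Price search with errors and truthful auctions\\ for subadditive valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study truthful combinatorial auctions for $m$ items, when nothing is known in advance about the valuations of the bidders. Assadi, Kesselheim and Singla [SODA 2021] designed universally truthful mechanisms with demand queries that approximate the optimal welfare within $O((\log\log m)^3)$ for subadditive valuations, and within $O((\log\log m)^2)$ for XOS valuations. We improve these ratios to $O((\log\log m)^2)$ and $O(\log\log m)$, respectively. One mechanism achieves both, and it asks each bidder a single query.

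The improvement has two sources. One is an analysis that compares a bidder to a run of the mechanism from which she is absent, and needs no supporting prices. The other is a search for prices that tolerates misleading outcomes. After $O(\log\log m)$ tentative auctions, every item has remained unsold in at least a fifth of them at a price that is, up to a small additive term, at most twice the highest price at which it was sold.
\end{abstract}

\section{Introduction}\label{sec:intro}

A seller of spectrum licenses, landing slots or advertising space faces buyers whose value for one item depends on which other items they get. The seller would like the items to go to those who value them most. However, the values are private, and a buyer may misreport them if this serves her. A basic question in algorithmic mechanism design is how much welfare can be guaranteed by an auction that is efficient and gives no incentive to misreport.

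In a \emph{combinatorial auction} there is a set $\M$ of $m$ items and there are $n$ bidders. Bidder $i$ has a private valuation $v_i:2^{\M}\to\mathbb{R}_{\ge0}$, which is monotone and satisfies $v_i(\emptyset)=0$. A mechanism gives the bidders disjoint bundles $A_1,\dots,A_n$ and charges them payments. The \emph{utility} of bidder $i$ is $v_i(A_i)$ minus her payment. The \emph{welfare} is $\sum_i v_i(A_i)$, and $\OPT$ denotes its maximum over all allocations.

A deterministic mechanism is \emph{truthful} if every bidder maximizes her utility by reporting her true valuation, whatever the others report. A randomized mechanism is \emph{universally truthful} if it is truthful for every outcome of its coin tosses.

We consider two classes of valuations.
\begin{itemize}
\item \textbf{Subadditive.} $v(S\cup T)\le v(S)+v(T)$ for all $S,T\subseteq\M$.
\item \textbf{XOS} (fractionally subadditive). $v$ is the pointwise maximum of finitely many nonnegative additive functions.
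\end{itemize}
The XOS class is contained in the subadditive class, and it contains the submodular valuations.

A valuation may take exponential space to describe, so mechanisms access it through queries.
\begin{itemize}
\item \textbf{Value query.} Given a bundle $S$, return $v(S)$.
\item \textbf{Demand query.} Given prices $p(j)\ge0$ and a set $X$ of available items, return a bundle $S\subseteq X$ that maximizes $v(S)-p(S)$. Here $p(S)=\sum_{j\in S}p(j)$, and ties are broken by a fixed rule.
\end{itemize}

If incentives are ignored, polynomially many demand queries give a $2$-approximation for subadditive valuations~\cite{Fei09}. It is a long-standing open problem how closely truthful mechanisms can match this. The best ratios that we are aware of are those of Assadi, Kesselheim and Singla~\cite{AKS21}: $O((\log\log m)^3)$ for subadditive valuations, and $O((\log\log m)^2)$ for XOS valuations. We remove a factor of $\log\log m$ from each. Whether a constant ratio is possible is not resolved here.

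Throughout, logarithms are in base $2$, and
\[
K=\lceil\log m\rceil+2,\qquad L=\lceil\log K\rceil,\qquad t=5L .
\]
Thus $L=\log\log m+O(1)$ for $m\ge2$.

\begin{theorem}\label{thm:main}
There is a universally truthful mechanism that asks each bidder at most one value or demand query, runs in polynomial time, and has expected welfare at least
\begin{enumerate}
\item $\frac{1}{200L^2}\OPT$, if the valuations are subadditive;
\item $\frac{1}{200L}\OPT$, if the valuations are XOS.
\end{enumerate}
Its payments are nonnegative, and a truthful bidder never has negative utility.
\end{theorem}

The mechanism follows the three-step outline of~\cite{AKS21}: sampling, tentative auctions, and selection. A random sample of the bidders determines $K$ price levels, each twice the previous one. The other bidders are split at random into $t$ groups. Each group takes part in its own tentative auction, in which all items are offered at posted prices. The price of an item in an auction depends on whether it was sold in the earlier ones. Finally, the outcome of one random auction is made binding.

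We depart from~\cite{AKS21} in two ways. The first is in the analysis. Earlier analyses fix supporting prices for an optimal allocation, and ask whether the mechanism learns them. For subadditive valuations this step loses a factor of $\log\log m$. We fix no such prices. Instead, we consider a run in which a given bidder is absent, and look at the offers for her optimal bundle that nobody took in that run. She could have taken these offers, and their prices can be charged to the revenue of the same run.

The second is in the choice of prices. Binary search guarantees one cheap untaken offer for every item. We use a search rule that guarantees such an offer in a constant fraction of the auctions.

\begin{proposition}\label{prop:search}
Consider $t$ rounds. In each round a rule chooses a level in $\{1,\dots,K\}$, and is then told either ``sold'' or ``unsold''. There is a deterministic polynomial time rule with the following property, for every sequence of answers in which level $K$ is never sold. Let $a$ be the highest level that was sold, with $a=0$ if there is none. Then in at least $L$ rounds the chosen level is at most $a+1$ and the answer is ``unsold''.
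\end{proposition}

The answers are not required to be consistent with each other. This matters, because whether an item is sold depends on the group of bidders and on the prices of all other items.

Section~\ref{sec:cover} also gives a bound that interpolates between the two parts of Theorem~\ref{thm:main}. Section~\ref{sec:tight} shows that the step of our analysis that separates the two classes is tight.

\subsection{Related work}

Dobzinski, Nisan and Schapira~\cite{DNS12} gave a universally truthful $O(\log^2m)$-approximation for XOS valuations. They used random sampling, posted prices, and a second price auction for the set of all items, and we use all three. Dobzinski~\cite{Dob07} obtained $O(\log m\log\log m)$ for subadditive valuations. For XOS valuations, the ratio was then improved to $O(\log m)$ by Krysta and V\"ocking~\cite{KV12}, to $O(\sqrt{\log m})$ by Dobzinski~\cite{Dob16}, and to $O((\log\log m)^3)$ by Assadi and Singla~\cite{AS19}, who learned prices over several rounds.

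Closest to our work is the mechanism of Assadi, Kesselheim and Singla~\cite{AKS21}. It runs a separate binary search on the price of each item, with a fresh random group of bidders in every step, and outputs the allocation of a random step. This framework is theirs. For subadditive valuations, their analysis builds on the prices of D\"utting, Kesselheim and Lucier~\cite{DKL20}, which we do not need.

Better ratios are known in the Bayesian model, where the valuations are drawn independently from known distributions. Posted item prices give a ratio of $2$ for XOS valuations~\cite{FGL15}, and of $O(\log\log m)$ for subadditive valuations~\cite{DKL20}. Correa and Cristi~\cite{CC23} proved a constant factor prophet inequality for subadditive valuations, and Kroll et al.~\cite{KMRS26} recently improved the constant to $4$. Chawla and Dang~\cite{CD26} obtained a constant factor from one sample per bidder. In our setting there are neither distributions nor samples. We do use the decomposition of welfare into utility and revenue from this literature. Our run with an absent bidder plays a role similar to that of the resampled valuations in~\cite{FGL15}.

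Binary search with wrong answers was studied by Rivest et al.~\cite{RMKWS80}. Querying a weighted median, and reducing the weights of the candidates that disagree with the answer, is a standard method for this problem (see for example~\cite{EKS16}). Proposition~\ref{prop:search} is a one-sided variant of that method.

\section{The mechanism}\label{sec:mechanism}

The analysis uses Proposition~\ref{prop:search} and the following lemma. Both are proved in Section~\ref{sec:proofs}.

For an integer $1\le\lambda\le L$, we say that a valuation $v$ is \emph{$\lambda$-coverable} if the following holds. Let $O\subseteq\M$, and let $X_1,\dots,X_t\subseteq O$ be such that every item of $O$ is in at least $L$ of these sets. Then there are subsets $S_\ell\subseteq X_\ell$ such that every item of $O$ is in exactly $\lambda$ of them, and
\[
\sum_{\ell=1}^t v(S_\ell)\ \ge\ \lambda\, v(O).
\]

\begin{lemma}[Covering lemma]\label{lem:cover}
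Subadditive valuations are $1$-coverable, and XOS valuations are $L$-coverable.
\end{lemma}

We now describe the mechanism. With probability $\frac12$, it asks every bidder for $v_i(\M)$, and sells $\M$ as one bundle in a second price auction. Otherwise, it performs the following steps.

\begin{enumerate}
\item \textbf{Sampling.} Every bidder $i$ independently gets a label $r_i\in\{0,1,\dots,t\}$. The label is $0$ with probability $\frac12$, and is each of $1,\dots,t$ with probability $\frac1{2t}$. Ask the bidders of label $0$ for their values for $\M$. Let $\psi$ be the largest answer, or $0$ if there are no such bidders. For $1\le k\le K$, the price of level $k$ is
\[
\pi_k=2^{k-1}\cdot\frac{\psi}{m}.
\]

\item \textbf{Tentative auctions.} Every item has its own copy of the rule of Proposition~\ref{prop:search}. For $\ell=1,\dots,t$, run round $\ell$ as follows.
\begin{itemize}
\item All $m$ items become available. If the rule of item $j$ chooses level $k$, then its price is $p_\ell(j)=\pi_k$.
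\item The bidders of label $\ell$ are visited in increasing order of their indices. Each of them is asked a demand query, with prices $p_\ell$ and the items still available in this round. Her answer $B_i$ is her \emph{tentative bundle}, and its items cease to be available in this round.
\item The rule of item $j$ is told ``sold'' if some bidder took $j$ in this round, and ``unsold'' otherwise.
\end{itemize}

\item \textbf{Selection.} Choose $\ell^*\in\{1,\dots,t\}$ uniformly at random, independently of the labels. Every bidder $i$ of label $\ell^*$ receives $B_i$ and pays $p_{\ell^*}(B_i)$. All other bidders receive nothing and pay nothing.
\end{enumerate}

The tentative bundles of one round are disjoint, so the output is an allocation. Each bidder is asked at most one query.

\begin{lemma}\label{lem:truthful}
The mechanism is universally truthful. Its payments are nonnegative, and a truthful bidder never has negative utility.
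\end{lemma}

\begin{proof}
Fix all coin tosses. The second price auction has the stated properties, so consider the other branch. A bidder whose label is not $\ell^*$ has utility $0$, regardless of her report.

Consider a bidder of label $\ell^*$. The prices $p_{\ell^*}$ depend only on the reports of bidders with smaller labels. The set of items available to her depends, in addition, only on the reports of those bidders of label $\ell^*$ who precede her. So her own report affects neither. A truthful report gives her an available bundle of maximum utility at these prices. This utility is nonnegative, because the empty bundle is available.
\end{proof}

From now on all bidders report truthfully. Fix an optimal allocation $(O_1,\dots,O_n)$, and a bidder $i^*$ that maximizes $v_i(\M)$. Let $V=v_{i^*}(\M)$. We may assume that $V>0$, as otherwise $\OPT=0$.

In the rest of this section we condition on the event $\mathcal{E}$ that the mechanism performs the three steps above and $r_{i^*}=0$. This event has probability $\frac14$. Given $\mathcal{E}$, the labels of the other bidders remain independent, with their original distributions. Moreover, $\psi=V$ regardless of these labels.

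For an item $j$, let $P(j)$ be the highest price at which $j$ is sold in any of the $t$ rounds, with $P(j)=0$ if it is never sold. We say that round $\ell$ is \emph{good} for $j$ if $j$ is unsold in that round and
\begin{equation}\label{eq:good}
p_\ell(j)\le 2P(j)+\frac Vm .
\end{equation}

\begin{lemma}\label{lem:good}
In every run in which $\mathcal{E}$ holds, every item has at least $L$ good rounds.
\end{lemma}

\begin{proof}
We have $\pi_K\ge 2V$. A bundle that contains an item of this price has negative utility for every bidder. Hence no item is sold at level $K$, and Proposition~\ref{prop:search} applies.

Let $a$ be the highest level at which $j$ is sold. In at least $L$ rounds, $j$ is unsold at a price of at most $\pi_{a+1}$. If $a\ge1$ then $\pi_{a+1}=2P(j)$, and if $a=0$ then $\pi_{a+1}=\frac Vm$.
\end{proof}

The \emph{tentative utility} of bidder $i$ is $u_i=v_i(B_i)-p_{r_i}(B_i)$ if $r_i\ge1$, and $u_i=0$ if $r_i=0$. It is always nonnegative. The next lemma is the main step of the analysis.

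\begin{lemma}\label{lem:fixed}
Let $i\ne i^*$ be a bidder whose valuation is $\lambda$-coverable. Then
\[
\frac{2t}{\lambda}\,\E[u_i\mid\mathcal{E}]+4\,\E[P(O_i)\mid\mathcal{E}]\ \ge\ v_i(O_i)-|O_i|\cdot\frac Vm .
\]
\end{lemma}

\begin{proof}
Fix the labels of all bidders other than $i$, with $r_{i^*}=0$. The run now depends only on $r_i$. We refer to the run with $r_i=0$ as the \emph{reference run}, and we write $\bar p_\ell$ and $\bar P$ for the values of $p_\ell$ and $P$ in it. For $1\le\ell\le t$, let $u_i(\ell)$ be the tentative utility of $i$ in the run with $r_i=\ell$.

\textbf{Utility.} Let $X_\ell$ be the set of items of $O_i$ for which round $\ell$ of the reference run is good. By Lemma~\ref{lem:good}, every item of $O_i$ is in at least $L$ of the sets $X_\ell$. Let $S_\ell\subseteq X_\ell$ be the subsets provided by $\lambda$-coverability.

Compare the run with $r_i=\ell$ to the reference run. Both have $\psi=V$, and both have the same bidders in rounds $1,\dots,\ell-1$. These rounds are therefore identical, and the prices of round $\ell$ are $\bar p_\ell$ in both runs. It follows that the bidders who precede $i$ in round $\ell$ take the same bundles in both runs. In the reference run, no bidder takes an item of $S_\ell$ in round $\ell$. Hence all of $S_\ell$ is available when $i$ is visited, and
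\[
u_i(\ell)\ \ge\ v_i(S_\ell)-\bar p_\ell(S_\ell).
\]
Sum this over $\ell$. Every item of $O_i$ is in exactly $\lambda$ of the sets $S_\ell$, and each time its price satisfies~\eqref{eq:good} in the reference run. So
\begin{equation}\label{eq:utility}
\sum_{\ell=1}^t u_i(\ell)\ \ge\ \lambda\Big(v_i(O_i)-2\bar P(O_i)-|O_i|\cdot\frac Vm\Big).
\end{equation}
Taking the expectation over $r_i$ alone, the left hand side equals $2t\,\E_{r_i}[u_i]$.

\textbf{Prices.} With probability $\frac12$ we have $r_i=0$, and then the actual run is the reference run. As $P$ is nonnegative in every run,
\begin{equation}\label{eq:prices}
\E_{r_i}[P(O_i)]\ \ge\ \tfrac12\,\bar P(O_i).
\end{equation}

Combining~\eqref{eq:utility} and~\eqref{eq:prices},
\[
\frac{2t}{\lambda}\,\E_{r_i}[u_i]+4\,\E_{r_i}[P(O_i)]\ \ge\ v_i(O_i)-|O_i|\cdot\frac Vm .
\]
The lemma follows by averaging over the labels of the other bidders.
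\end{proof}

The presence of bidder $i$ in one round may completely change the later rounds. The proof does not need to control this effect. It is enough that she is absent with constant probability.

\section{Searching and covering}\label{sec:proofs}

We now supply the two proofs that were postponed, and then derive Theorem~\ref{thm:main}.

\subsection{A lower bound on the number of good rounds}\label{sec:search}

Think of each level $k$ as a guess for the lowest level at which the item is never sold. A sale at level $k$ or above refutes this guess. A failure to sell at level $k$ or below counts as one round in which the item was offered cheaply and was not taken, if the guess turns out to be right. The rule forces every guess to be either refuted or credited with many such rounds.

\begin{proof}[Proof of Proposition~\ref{prop:search}]
The rule maintains a weight $w(k)$ for every level, initially equal to $1$. Let $W=\sum_k w(k)$. In each round the rule chooses the \emph{weighted median}, namely the smallest level $\mu$ with $\sum_{k\le\mu}w(k)\ge\frac W2$. It then updates the weights.
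\begin{itemize}
\item If the answer is ``sold'', it sets $w(k)=0$ for all $k\le\mu$.
\item If the answer is ``unsold'', it halves $w(k)$ for all $k\ge\mu$.
\end{itemize}

By the choice of $\mu$, the levels $k\le\mu$ have total weight at least $\frac W2$, and so do the levels $k\ge\mu$. Hence the first update decreases $W$ by at least $\frac W2$, and the second by at least $\frac W4$. As $K\le2^L$ and $t=5L$, after the last round we have
\[
W\ \le\ K\Big(\frac34\Big)^{t}\ \le\ \Big(2\cdot\frac{243}{1024}\Big)^{L}\ <\ 2^{-L}.
\]

Level $K$ is never sold, so $a+1$ is one of the levels. Its weight is never set to $0$, because all sales are at levels at most $a$. Its weight is halved exactly in those rounds in which $\mu\le a+1$ and the answer is ``unsold''. If there are $N$ such rounds, then $2^{-N}=w(a+1)\le W<2^{-L}$. Hence $N>L$.
\end{proof}

\subsection{From good rounds to value}\label{sec:cover}

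\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $O$ and $X_1,\dots,X_t$ be as in the definition of coverability.

Suppose that $v$ is subadditive. Keep each item in only one of the sets that contain it. The resulting sets $S_\ell$ partition $O$, and so $\sum_\ell v(S_\ell)\ge v(O)$.

Suppose that $v$ is XOS. Keep each item in exactly $L$ of the sets that contain it. There is an additive function $f\le v$ with $f(O)=v(O)$. Then $\sum_\ell v(S_\ell)\ge\sum_\ell f(S_\ell)=L\,v(O)$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The claims about incentives and payments are Lemma~\ref{lem:truthful}, and the claims about queries and running time are clear from the description. We show that if all valuations are $\lambda$-coverable, then the expected welfare is at least
\begin{equation}\label{eq:ratio}
\frac{\lambda}{8t^2}\,\OPT=\frac{\lambda}{200L^2}\,\OPT .
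\end{equation}
By Lemma~\ref{lem:cover}, this gives both parts of the theorem.

Let $T=\sum_{i:\,r_i\ge1}v_i(B_i)$ be the total value of the tentative bundles of all rounds. It equals $\sum_i u_i$ plus the total price of these bundles. Every item $j$ with $P(j)>0$ is sold at price $P(j)$ in some round, so this total price is at least $P(\M)$. Hence
\[
T\ \ge\ \sum_i u_i+P(\M).
\]
Sum the inequality of Lemma~\ref{lem:fixed} over all $i\ne i^*$. The bundles $O_i$ are disjoint and $v_{i^*}(O_{i^*})\le V$, so
\[
\frac{2t}{\lambda}\,\E\Big[\sum_i u_i\;\Big|\;\mathcal{E}\Big]+4\,\E[P(\M)\mid\mathcal{E}]\ \ge\ \OPT-2V .
\]
Since $\frac{2t}{\lambda}\ge10$, it follows that $\E[T\mid\mathcal{E}]\ge\frac{\lambda}{2t}(\OPT-2V)$.

The selection step keeps each round with probability $\frac1t$. So the expected welfare given $\mathcal{E}$ is at least $\frac{\lambda}{2t^2}(\OPT-2V)$. The event $\mathcal{E}$ has probability $\frac14$. The second price auction is run with probability $\frac12$, and its welfare is $V$. In all other cases the welfare is nonnegative. Altogether, the expected welfare is at least
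\[
\frac V2+\frac{\lambda}{8t^2}\,(\OPT-2V)\ \ge\ \frac{\lambda}{8t^2}\,\OPT,
\]
where we used $\frac{\lambda}{4t^2}\le\frac12$. This proves~\eqref{eq:ratio}.
\end{proof}

The better ratio needs much less than the XOS property. Bangachev and Weinberg~\cite{BW25} introduced a hierarchy between the two classes. For an integer $q\ge2$, a valuation $v$ is \emph{$q$-partitioning} if the following holds. For every partition of a set $S$ into $q$ possibly empty parts $C_1,\dots,C_q$, and all nonnegative weights $(\alpha_I)_{I\subseteq\{1,\dots,q\}}$ with $\sum_{I\ni c}\alpha_I\ge1$ for every $c$,
\[
\sum_I\alpha_I\, v\Big(\bigcup_{c\in I}C_c\Big)\ \ge\ v(S).
\]
Every $q$-partitioning valuation is subadditive, and every XOS valuation is $q$-partitioning for all $q$.

\begin{proposition}\label{prop:partitioning}
For $q$-partitioning valuations, the approximation ratio of the mechanism is at most $200L\,\lceil 5L/\lfloor\log q\rfloor\rceil$. In particular, it is $O(\log\log m)$ when $q\ge(\log m)^{\varepsilon}$ for a constant $\varepsilon>0$.
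\end{proposition}

\begin{proof}
Let $h=\lfloor\log q\rfloor$, $b=\lceil t/h\rceil$ and $\lambda=\lceil L/b\rceil$. By~\eqref{eq:ratio}, it suffices to show that a $q$-partitioning valuation $v$ is $\lambda$-coverable.

Let $O$ and $X_1,\dots,X_t$ be as in the definition. Split $\{1,\dots,t\}$ into $b$ blocks of at most $h$ indices each. For every item $j\in O$, some block has at least $\lambda$ indices $\ell$ with $j\in X_\ell$. Assign $j$ to such a block, and put it in $S_\ell$ for exactly $\lambda$ of these indices.

Fix a block $D$, and let $O^D$ be the set of items assigned to it. Partition $O^D$ according to which of the sets $S_\ell$, $\ell\in D$, contain the item. There are at most $2^h\le q$ parts. Each such $S_\ell$ is a union of parts, and each part is contained in at least $\lambda$ of them. Giving these sets weight $\frac1\lambda$ each, we get $\sum_{\ell\in D}v(S_\ell)\ge\lambda\,v(O^D)$. Summing over the blocks and using subadditivity gives $\sum_\ell v(S_\ell)\ge\lambda\,v(O)$.
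\end{proof}

\subsection{Tightness of the covering lemma}\label{sec:tight}

Every item is good in a fifth of the rounds, and one might hope that this helps also for subadditive valuations. The following set cover valuation shows that the number of good rounds alone does not.

Let $O$ have one item for every subset of $\{1,\dots,t\}$ of size $L$. There are at most $2^{5L}=(\log m)^{O(1)}$ such items, so they fit in $\M$ when $m$ is large. Items outside $O$ are worthless. Let $X_\ell$ be the set of items that contain $\ell$. Then every item of $O$ is in exactly $L$ of the sets $X_\ell$. For $S\subseteq O$, let $v(S)$ be the smallest number of sets $X_\ell$ that cover $S$. This valuation is monotone and subadditive.

A collection of these sets covers $O$ if and only if fewer than $L$ of them are left out. Hence $v(O)=t-L+1=4L+1$. On the other hand, any subsets $S_\ell\subseteq X_\ell$ satisfy
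\[
\sum_{\ell=1}^t v(S_\ell)\ \le\ 5L\ <\ \tfrac54\,v(O).
\]
So $v$ is not $\lambda$-coverable for any $\lambda\ge2$. This is a statement about Lemma~\ref{lem:cover}, and not a lower bound on the ratio of the mechanism.

\section{Discussion}

We have given a universally truthful mechanism with approximation ratio $O((\log\log m)^2)$ for subadditive valuations, and $O(\log\log m)$ for XOS valuations. We prove no lower bounds for truthful mechanisms.

For XOS valuations, our analysis loses only constant factors before the selection step. When no single bidder dominates the instance, the tentative bundles have a constant fraction of the optimal welfare in expectation. The remaining factor of $\log\log m$ is lost because an item may be sold in many rounds, and only one round is kept.

For subadditive valuations a second factor is lost, because the good rounds of different items need not coincide. By Section~\ref{sec:tight}, avoiding this loss requires more information than the number of good rounds of each item. One could try to coordinate the searches of different items, or to use prices for bundles. We do not know whether a ratio of $O(\log\log m)$ can be achieved for all subadditive valuations.

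\end{document}
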